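# Quenched and nonequilibrium invariance principles for a tagged particle in symmetric exclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-range symmetric exclusion on $\mathbb Z^d$, excluding only the one-dimensional nearest-neighbour case. The process starts from deterministic configurations that have a macroscopic density profile and whose mesoscopic density stays away from $0$ and $1$. We prove that any prescribed particle converges, under diffusive scaling, to a diffusion driven by the solution of the hydrodynamic equation. This gives the nonequilibrium invariance principle for a single tagged particle. It also gives the almost sure invariance principle in equilibrium, answering a question of Kipnis and Varadhan.

## 1. Introduction

### 1.1 The model

Let $p$ be a symmetric, finitely supported probability on $\mathbb Z^d\setminus\{0\}$ whose support generates $\mathbb Z^d$. We exclude the case $d=1$, $p(\pm1)=1/2$, in which a tagged particle is subdiffusive.

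Call $x,y$ *neighbours*, and $\{x,y\}$ an *edge*, if $p(y-x)>0$. Each edge carries an independent Poisson clock of rate $p(y-x)$. If an edge rings while exactly one of its endpoints is occupied, that particle crosses the edge. Otherwise nothing happens.

We identify $\eta\in\Omega=\{0,1\}^{\mathbb Z^d}$ with its set of occupied sites and put $(\tau_x\eta)(y)=\eta(x+y)$. The unlabelled configuration at time $t$ is $\eta_t$, and $X_t^x$ is the position of the particle that started at $x$. Let $\nu_a$ be the Bernoulli measure of density $a$, and let $\nu_a^*=\nu_a(\,\cdot\mid\eta(0)=1)$.

The bulk diffusion matrix is $D=\frac12\sum_z p(z)zz^{\mathsf T}$. To define the self-diffusion matrix $S(a)$, take $v\in\mathbb R^d$ and a local function $\psi$, and set
$$V_{v,\psi}(\eta,x)=v\cdot x+\psi(\tau_x\eta).$$
For such a function $V$, let $\nabla_{xy}V(\omega)$ be its change when $\{x,y\}$ rings, the configuration being $\omega$ and the tagged particle being at $0$. Then $S(a)$ is the symmetric matrix given by
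$$v\cdot S(a)v=\inf_\psi\mathcal D_a(V_{v,\psi}),\qquad \mathcal D_a(V)=\frac12\sum_{\{x,y\}}p(y-x)\int(\nabla_{xy}V)^2\,d\nu_a^*.\tag{1.1}$$

### 1.2 Previous results

**In equilibrium.** Kipnis and Varadhan [KV] proved that, for the process started from $\nu_a^*$, the rescaled tagged particle converges to Brownian motion with covariance $2S(a)$. They asked in [KV, Remark 1.10] whether this holds for almost every initial configuration. Giunti, Gu and Mourrat [GGM] record this question as open. Motivated by it, they prove diffusive heat kernel bounds, in moments with respect to $\nu_a^*$.

**Out of equilibrium.** Building on Quastel's hydrodynamic limit for coloured particles [Q], Rezakhanlou [R] proved propagation of chaos. This identifies the limit of a particle *chosen at random*, but says nothing about a prescribed particle. Limit theorems for a prescribed particle are known for:

- one-dimensional nearest-neighbour exclusion (Jara and Landim [JL]);
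- one-dimensional locally interacting Brownian motions (Grigorescu [G]);
- one-dimensional zero-range processes (Jara, Landim and Sethuraman [JLS1, JLS2]);
- exclusion with heavy-tailed jumps (Jara [J]).

The finite-range exclusion process is posed as an open problem in [J]. I know of no later solution of that problem or of the question in [KV].

### 1.3 New results

Fix $\alpha\in(0,1/2)$ and $\kappa\in(0,1/2)$, and put $L=\lceil N^\alpha\rceil$. A *block* is a cube $Lk+\{0,\dots,L-1\}^d$ with $k\in\mathbb Z^d$. It is *$\kappa$-balanced* if its fraction of occupied sites lies in $[\kappa,1-\kappa]$. Write $B(x,r)=\{y\in\mathbb Z^d:|y-x|_\infty\le r\}$.

Let $\eta^N\in\Omega$ and $x_N\in\eta^N$ be deterministic. We assume:

**(H1)** $x_N/N\to y_0$, and $N^{-d}\sum_{x\in\eta^N}\delta_{x/N}\to\rho_0(y)\,dy$ vaguely.

**(H2)** For all large $N$, every block meeting $B(x_N,N\log N)$ is $\kappa$-balanced.

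Thus $\kappa\le\rho_0\le1-\kappa$ almost everywhere. No continuity of $\rho_0$ is required. Let $\rho(t,y)$ be the bounded solution of $\partial_t\rho=\nabla\cdot D\nabla\rho$ with initial value $\rho_0$, and put
$$b=\Big(S'(\rho)+\frac{S(\rho)-D}{\rho}\Big)\nabla\rho .$$

**Theorem 1.1.** *Assume (H1) and (H2), start from $\eta^N$, and let $X_t=X_t^{x_N}$. Then $(X_{tN^2}/N)_{t\ge0}$ converges in law, in the Skorokhod space, to the unique weak solution of*
$$dZ_t=b(t,Z_t)\,dt+\sqrt{2S(\rho(t,Z_t))}\,dW_t,\qquad Z_0=y_0.\tag{1.2}$$

**Corollary 1.2 (nonequilibrium invariance principle).** *Let $\rho_0:\mathbb R^d\to[\kappa,1-\kappa]$ be almost everywhere continuous. Put a tagged particle at $0$, and occupy each $x\neq0$ independently with probability $\rho_0(x/N)$. Then $(X_{tN^2}/N)_{t\ge0}$ converges in law to the solution of (1.2) with $y_0=0$.*

**Corollary 1.3 (quenched invariance principle).** *Let $0<a<1$. For $\nu_a^*$-almost every initial configuration, $(X^0_{tN^2}/N)_{t\ge0}$ converges in law to Brownian motion with covariance $2S(a)$.*

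In both corollaries, Hoeffding's inequality and the Borel–Cantelli lemma give (H1) and (H2) almost surely, with a suitable $\kappa$. So both follow from the theorem.

### 1.4 The idea

The difficulty can be seen in the local replacement lemma of [JLS1]. It proves local equilibrium around the tagged particle without a spatial average, by comparing the available entropy with the dissipation caused by moves near the tag during a time $N^2$. The available entropy is of order $N^d$, which confines that argument to $d=1$. Those authors also point out that other models would require replacing a current multiplied by $N$.

We also compare entropy with dissipation, but use the entropy of the tag's position *conditional on the unlabelled configuration*. This entropy is $O(\log N)$ in every dimension.

Its growth controls the spatial gradient of the conditional law (Sections 3 and 4). Nash's method [N] then gives diffusive bounds and tightness (Section 5). Finally, the current multiplied by $N$ is expressed through differences of the conditional law between two particles. These differences converge to a harmonic function of a two-particle process, which a Liouville theorem identifies (Sections 6 and 7).

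## 2. Conventions and quoted results

Constants $c,C>0$ may change from line to line. They depend only on $p$ and on the parameters fixed in the section at hand. A quantity is *negligible* if it is $O(N^{-k})$ for every $k$, uniformly in the other variables. For $f:\mathbb Z^d\to\mathbb R$, let $\nabla f(x)=(f(x+e_k)-f(x))_{k\le d}$. All statements remain valid when $N$ runs along a subsequence.

A *stirring path* crosses every ringing edge incident to its position. It is a rate-one random walk with step law $p$, and the occupation variable is constant along it. Its kernel $p_t$ satisfies the local central limit theorem and, for $t\ge1$, the standard bounds
$$p_t(z)\ge c_At^{-d/2}\quad(|z|\le A\sqrt t),\qquad \sum_z|\nabla p_t(z)|\le Ct^{-1/2}.\tag{2.1}$$

A *chain* of length $k$ is a sequence of rings, at increasing times, of edges $\{x_0,x_1\},\dots,\{x_{k-1},x_k\}$. The expected number of such chains in $[0,t]$ with $x_0$ given, or with $x_k$ given, is
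$$t^k/k!.\tag{2.2}$$
Particles and stirring paths move along chains. In particular, their displacements in unit time have all exponential moments, uniformly in the configuration.

If $\eta_0\sim\nu_a$, then $\eta_T$ together with the time-reversed clocks on $[0,T]$ has the same law as $\eta_0$ together with the original clocks. The reversed clocks carry every particle back along its trajectory. We call this property *time reversal*.

We use the following published facts.

**(F1)** [L, Section VIII.1] For a deterministic initial configuration, $E\eta_t(x)=\sum_yp_t(x-y)\eta_0(y)$, and
$$E\prod_{x\in A}\eta_t(x)\le\prod_{x\in A}E\eta_t(x)$$
for every finite set $A$. The same holds for $1-\eta_t$. Every invariant probability measure is a mixture of the measures $\nu_a$.

**(F2)** [KV], [KLO, Chapter 6] The process $\tau_{X_t}\eta_t$ is reversible for $\nu_a^*$. Local functions form a core for its generator in $L^2(\nu_a^*)$, and its Dirichlet form on them is $\psi\mapsto\mathcal D_a(V_{0,\psi})$. The matrix $S(a)$ is positive definite for $0<a<1$.

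**(F3)** [LOV] The map $a\mapsto S(a)$ is $C^\infty$.

Two standard results on diffusions and Markov kernels are quoted in Section 8.

## 3. An exchange inequality

Two particles form a *free pair* if they are neighbours and at least one of them has an empty neighbour. Using holes to permute nearby particles is a familiar device [Q, GGM]. We need it in the following form.

**Lemma 3.1.** *Let $x,y$ be a free pair in $\eta_0$. There are a simple cycle $\mathcal C$ of length at most six through $x$ and $y$, and events $A_0,A_1$ of probability at least $c$, determined by the clocks in $[0,1]$, such that*
$$\mathrm{Law}\big(\eta_1,X_1^y,(X_1^w)_{w\in\eta_0\setminus\mathcal C}\mid A_0\big)=\mathrm{Law}\big(\eta_1,X_1^x,(X_1^w)_{w\in\eta_0\setminus\mathcal C}\mid A_1\big).$$

*Proof.* We first find a cycle containing the edge $\{x,y\}$ and a hole. For this purpose we may suppose that $y=x+z$ and that a neighbour $x+z'$ of $x$ is empty.

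If $z'\ne-z$, use the cycle $x,\ x+z,\ x+z+z',\ x+z'$. If $z'=-z$, choose $z''\neq\pm z$ in the support of $p$; this is possible by our assumption on $p$. When $z''=\pm2z$, use the triangle $x-z,\ x,\ x+z$. Otherwise use
$$x-z,\quad x,\quad x+z,\quad x+z+z'',\quad x+z'',\quad x-z+z''.$$

Orient $\mathcal C$ so that $y$ follows $x$. List its occupied sites in cyclic order as $z_1,\dots,z_m$, with an empty site immediately after $z_m$. Move the particle at $z_m$ one step forward. Then move the particle at $z_k$ to $z_{k+1}$ along the cycle, for $k=m-1,\dots,1$. Finally move the particle that started at $z_m$ on to $z_1$. These at most six jumps restore the configuration and take the particle at $x$ to $y$.

Let $A_0$ be the event that no edge touching $\mathcal C$ rings in $[0,1]$. Let $A_1$ be the event that the rings of these edges are exactly the sequence just described. The other clocks are independent of both events, and they produce the same evolution outside $\mathcal C$ in both cases. ∎

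Fix an initial configuration $\eta$, a function $f:\eta\to\mathbb R$, and an arbitrary measurable function $\Gamma:\Omega\times\mathbb Z^d\to\mathbb R$. For $i\in\eta$ put
$$\mathrm{err}_T(i)=E_\eta\big[(\Gamma(\eta_T,X_T^i)-f(i))^2\big].$$
The next lemma says that if the values of $f$ can be recovered from the later unlabelled configuration, then $f$ is nearly constant. Put $T_r=3r^4$.

**Lemma 3.2.** *Let $r\ge1$ be an integer, and suppose that $B(o,r)$ contains a hole. Then, for all $x,y\in\eta\cap B(o,r)$,*
$$(f(x)-f(y))^2\le Cr^{11d}\sum_{i\in\eta\cap B(o,Cr^2)}\mathrm{err}_{T_r}(i),$$
*where $C$ depends only on $p$.*

*Proof.* Suppose $f(x)<f(y)$. Let $B=B(o,3Ar^2)$, where $A$ is a large constant chosen below. There is an interval $(\lambda,\lambda+\delta)\subset[f(x),f(y)]$ that contains no value of $f$ on $\eta\cap B$ and has length
$$\delta\ge(f(y)-f(x))/|B|.$$
Colour particle $i$ red if $f(i)\le\lambda$, and blue otherwise.

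*Step 1: opposite colours meet.* Let $Y^x,Y^y$ be the stirring paths from $x,y$. They always sit on occupied sites. Let $\tau$ be the first time at which the particle on $Y^x$, or the particle on $Y^y$, has a neighbour of the opposite colour.

Up to and including time $\tau$, the particle on $Y^x$ is red and the particle on $Y^y$ is blue. Indeed, at each jump up to that time, the path either carries its particle along or moves onto a particle of the same colour. Hence $\tau$ is at most the first time at which $Y^x$ and $Y^y$ are neighbours.

Until they are neighbours, $Y^x-Y^y$ is a rate-two random walk. Such a walk must visit the support of $p$ before it visits $0$. Therefore
$$P(\tau\le r^2)\ge p_{2r^2}(x-y)\ge c_0r^{-d}.$$

Fix a hole in $B(o,r)$. By (2.2), for large $A$ the following two statements hold on $[0,r^2]$ except with probability $C(Ar^2)^de^{-cAr^2}$:

- the stirring paths from $x$, from $y$ and from the hole stay in $B(o,Ar^2)$;
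- every particle that visits $B(o,Ar^2)$, or a neighbour of this set, started in $B$.

Choose $A$ so that the exceptional probability is at most $c_0r^{-d}/2$ for every $r\ge1$. By the pigeonhole principle, there are deterministic $i,j\in\eta\cap B$ of opposite colours such that
$$P\big(\tau\le r^2,\ X^i_\tau,X^j_\tau\text{ are neighbours in }B,\ \eta_\tau\text{ has a hole in }B\big)\ge cr^{-d}|B|^{-2}\ge cr^{-5d}.$$

*Step 2: a hole arrives.* On this event, choose a hole of $\eta_\tau$ in $B$. By (2.1) and the strong Markov property, with conditional probability at least $cr^{-2d}$ its stirring path is at the site $X_\tau^i$ at time $\tau+r^4$. Neither $i$ nor $j$ can move before one of them has an empty neighbour. So the first time $\sigma$ at which $i,j$ form a free pair satisfies
$$P(\sigma\le T_r-1)\ge cr^{-7d}.$$

*Step 3: exchange.* Condition on the past at $\sigma\le T_r-1$ and apply Lemma 3.1. By the Markov property, the law of $\Gamma(\eta_{T_r},X^j_{T_r})$ given $A_0$ equals the law of $\Gamma(\eta_{T_r},X^i_{T_r})$ given $A_1$. If $G$ has this law, then
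$$\delta^2\le(f(i)-f(j))^2\le2E(G-f(i))^2+2E(G-f(j))^2.$$
Thus $\mathrm{err}_{T_r}(i)+\mathrm{err}_{T_r}(j)\ge cr^{-7d}\delta^2$. Since $|B|^2\le Cr^{4d}$, the lemma follows. ∎

Suppose that $\eta$ has both particles and holes. Let $R(x)$ be the least integer $r\ge3$ such that $B(x,r-2)$ contains a particle and a hole. Let $\pi(x)$ be the particle nearest to $x$ in the sup norm, with ties broken lexicographically. Extend $f:\eta\to\mathbb R$ to $\mathbb Z^d$ by $\tilde f=f\circ\pi$.

The points $\pi(x)$ and $\pi(x+e_k)$ lie in $B(x,R(x))$. With $K=13d+6$, Lemma 3.2 therefore gives
$$R(x)^{-K}|\nabla\tilde f(x)|^2\le C\sum_{r\ge3}r^{-2d-6}\sum_{i\in\eta\cap B(x,Cr^2)}\mathrm{err}_{T_r}(i).\tag{3.1}$$
A different $\Gamma$ may be used for each $r$.

## 4. The conditional law of the tag

Start from a deterministic configuration with a tagged particle $X$ and at least one hole. Fix a jointly measurable version of
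$$u_t(x)=P(X_t=x\mid\eta_t).$$
This is a probability on $\eta_t$. Below, $R$ and the extension $\tilde u_t$ are computed in $\eta_t$. Define
$$\Phi(t)=E\sum_xu_t(x)^2,\qquad H(t)=-E\sum_xu_t(x)\log u_t(x),$$
$$\mathcal E(t)=E\sum_xR(x)^{-K}|\nabla\tilde u_t(x)|^2,\qquad \mathcal I(t)=E\sum_xR(x)^{-K}\big|\nabla\sqrt{\tilde u_t}(x)\big|^2.$$
Let $M(t)=\sup_{s\le t}E|X_s-X_0|$, so that $M(t)\le Ct$. Then
$$-\log\Phi(t)\le H(t)\le d\log(1+M(t))+C\le C\log(2+t).\tag{4.1}$$
The first inequality is Jensen's. For the second, $H(t)$ is at most the entropy of $X_t$, which is bounded by comparison with the probability proportional to $e^{-|x-X_0|/(1+M(t))}$.

**Lemma 4.1.** *$\Phi$ is nonincreasing and $H$ is nondecreasing. For $s>0$,*
$$\int_s^\infty\mathcal E(t)\,dt\le C\Phi(s),\qquad\int_s^{2s}\mathcal I(t)\,dt\le C\big(1+H(4s)-H(s)\big).\tag{4.2}$$

*Proof.* Let $\mathcal G$ be generated by $\eta_t$ and the clocks in $(t,t+T]$. The motion of the particles defines a $\mathcal G$-measurable bijection from $\eta_t$ to $\eta_{t+T}$. Let $\hat u$ be the image of $u_t$ under it.

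These clocks are independent of $(\eta_t,X_t)$, so $\hat u(y)=P(X_{t+T}=y\mid\mathcal G)$. It follows that $u_{t+T}=E[\hat u\mid\eta_{t+T}]$. Hence
$$E\sum_y(\hat u(y)-u_{t+T}(y))^2=\Phi(t)-\Phi(t+T).$$
Since relative entropy dominates the squared Hellinger distance, also
$$E\sum_y\Big(\sqrt{\hat u(y)}-\sqrt{u_{t+T}(y)}\Big)^2\le E\sum_y\hat u(y)\log\frac{\hat u(y)}{u_{t+T}(y)}=H(t+T)-H(t).$$
This proves the monotonicity statements.

Condition on $\eta_t$. Apply (3.1) with $f=u_t$ and $\Gamma=u_{t+T_r}$, and then with their square roots. Summing over $x$ and taking expectations gives
$$\mathcal E(t)\le C\sum_{r\ge3}r^{-6}[\Phi(t)-\Phi(t+T_r)],\qquad \mathcal I(t)\le C\sum_{r\ge3}r^{-6}[H(t+T_r)-H(t)].$$
The integral of $\Phi(t)-\Phi(t+T_r)$ over $[s,\infty)$ is at most $T_r\Phi(s)$. The integral of $H(t+T_r)-H(t)$ over $[s,2s]$ is at most $T_r(H(4s)-H(s))$ if $T_r\le2s$. Otherwise it is at most $CT_r\log T_r$, by (4.1). Since $\sum_rr^{-6}T_r\log T_r<\infty$, (4.2) follows. ∎

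The drift of the tag can be written in terms of differences of $u_t$. Let $\phi$ have at most linear growth, and put $\Delta_p\phi(x)=\sum_zp(z)(\phi(x+z)-\phi(x))$. Dynkin's formula gives
$$\frac d{dt}E\phi(X_t)=E\Delta_p\phi(X_t)-E\sum_{x,y\in\eta_t}p(y-x)u_t(x)(\phi(y)-\phi(x)).$$
Symmetrizing in $x$ and $y$, we obtain
$$\frac d{dt}E\phi(X_t)=E\Delta_p\phi(X_t)+\frac12E\sum_{x,y\in\eta_t}p(y-x)\big(u_t(y)-u_t(x)\big)\big(\phi(y)-\phi(x)\big).\tag{4.3}$$

## 5. Diffusive bounds and tightness

Fix $2\alpha<\beta<\gamma<1$. Let $\mathcal B_N(\kappa)$ be the set of pairs $(\eta,x)$ such that $x\in\eta$ and every block meeting $B(x,N^4)$ is $\kappa$-balanced.

**Proposition 5.1.** *For all large $N$, uniformly over initial states in $\mathcal B_N(\kappa)$,*
$$\Phi(t)\le Ct^{-d/2}\qquad(N^\gamma\le t\le N^3),\tag{5.1}$$
$$M(t)\le C\big(\sqrt t+N^{(1+\gamma)/2}\big)\qquad(t\le N^{5/2}).\tag{5.2}$$

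The proof follows the scheme of Nash [N]. Degenerate weights are handled by Hölder's inequality, as in work on random conductances [ADS, MO].

*Proof.* Take $X_0=0$ and $\ell=\lceil N^{\alpha/(2d)}\rceil$. For $t\le N^3$, the probability that $X_t\notin B(0,N^{7/2})$ is negligible by (2.2).

*Step 1: the environment.* Let $N^\beta\le t\le N^3$. By (2.1), replacing $p_t(x-\cdot)$ by its block averages causes an $\ell^1$ error of at most $CL/\sqrt t=o(1)$. Hence
$$\kappa/2\le E\eta_t(x)\le1-\kappa/2\qquad(x\in B(0,N^4/2)).\tag{5.3}$$
We claim that, outside an event of negligible probability, every cube $\Lambda\subset B(0,N^4/3)$ of side at least $\ell$ satisfies
$$|\Lambda\cap\eta_t|\ge\kappa|\Lambda|/4,\qquad\sum_{x\in\Lambda}R(x)^{dK}\le C|\Lambda|.\tag{5.4}$$

By (F1), exponential moments with positive parameter of the number of holes, or of particles, are bounded by those for independent variables. Chernoff's bound gives the first inequality.

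For the second, let $J=\lceil\log^2N\rceil$ and $3\le j\le J$. If $R(x)>j$, then $B(x,j-2)$ is full or empty. Split $\Lambda$ into residue classes modulo $2j$. Within one class $I$ these balls are disjoint. Let $Y$ count the full ones. Expanding $e^Y$ as a product and using (F1) and (5.3) gives
$$Ee^Y\le\exp(2|I|e^{-cj}).$$
So $P(Y>2|I|e^{-cj}+J)\le e^{-J}$, and the same holds for the empty balls.

There are only polynomially many cubes and classes. Outside a negligible event we therefore have $R\le J$ on $B(0,N^4/3)$ and
$$\#\{x\in\Lambda:R(x)>j\}\le4|\Lambda|e^{-cj}+2J(2j)^d\qquad(3\le j\le J).$$
Multiply by $j^{dK-1}$ and sum over $j$. Since $|\Lambda|$ dominates every power of $J$, this proves (5.4).

*Step 2: proof of (5.1).* Put $q=2d/(d+1)$. Let $\Lambda$ be a cube of side $n$, and let $\bar w$ be the mean of $w$ on $\Lambda$. With norms normalized by $|\Lambda|$, the discrete Sobolev–Poincaré inequality and Hölder's inequality give
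$$\|w-\bar w\|_2\le Cn\|\nabla w\|_q\le Cn\|R^{K/2}\|_{2d}\,\|R^{-K/2}\nabla w\|_2.$$
Take $w=\tilde u_t$. Under (5.4),
$$\sum_{\Lambda\cap\eta_t}u_t^2\le\sum_\Lambda(w-\bar w)^2+\frac{u_t(\Lambda)^2}{|\Lambda\cap\eta_t|}\le Cn^2\sum_\Lambda R^{-K}|\nabla\tilde u_t|^2+Cn^{-d}u_t(\Lambda)^2.$$
Sum over disjoint cubes covering $B(0,N^{7/2})$ and take expectations. Absorbing negligible errors, we get
$$\Phi(t)\le Cn^2\mathcal E(t)+Cn^{-d}\qquad(\ell\le n\le N^2,\ N^\beta\le t\le N^3).$$

Integrate over $[s,2s]$ with $n=\lfloor\delta\sqrt s\rfloor$, and use Lemma 4.1. For $\Psi(s)=s^{d/2}\Phi(s)$ this yields
$$\Psi(2s)\le C\delta^2\Psi(s)+C_\delta\qquad(N^\beta\le s\le N^3/2).$$
Choose $\delta$ so that $C\delta^2\le2^{-d/(\gamma-\beta)}$. On $[N^\beta,2N^\beta]$ we have $\Psi\le CN^d$. Reaching any $t\ge N^\gamma$ from this interval takes at least $(\gamma-\beta)\log_2N-1$ doublings. Iteration proves (5.1).

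*Step 3: the drift.* Put
$$G(t)=E\sum_{x,y\in\eta_t}p(y-x)|u_t(y)-u_t(x)|.$$
The sum is always at most $2$. Up to a negligible error, we may thus restrict to the event (5.4) and bound the sum by $C\sum_{B(0,2N^{7/2})}|\nabla\tilde u_t|$.

Cover this ball by disjoint cubes $\Lambda$ of side $\ell$. Let $w=\sqrt{\tilde u_t}$ and $I_\Lambda=\sum_\Lambda R^{-K}|\nabla w|^2$. By (5.4),
$$\sum_\Lambda|\nabla w|\le C(|\Lambda|I_\Lambda)^{1/2},$$
and some particle in $\Lambda$ has $u_t\le Cu_t(\Lambda)/|\Lambda|$. Therefore, on $\Lambda$ and on each $\Lambda+e_k$,
$$w\le C(u_t(\Lambda)/|\Lambda|)^{1/2}+C(|\Lambda|I_\Lambda)^{1/2}.$$
Multiplying the last two bounds gives
$$\sum_\Lambda|\nabla\tilde u_t|\le C(u_t(\Lambda)I_\Lambda)^{1/2}+C\ell^dI_\Lambda.$$
By Cauchy–Schwarz, for $N^\beta\le t\le N^3$,
$$G(t)\le C\sqrt{\mathcal I(t)}+C\ell^d\mathcal I(t)+N^{-3}.$$

Let $N^\gamma\le s\le N^3/2$. Use (4.3) on $[s,2s]$ with $\phi(x)=\sqrt{s+|x|^2}$. This function is 1-Lipschitz and satisfies $|\Delta_p\phi|\le C/\sqrt s$. Since $\ell^d\log N\le\sqrt s$, (4.1) and (4.2) give
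$$M(2s)\le M(s)+C\sqrt s\,\big(1+H(4s)-H(s)\big)^{1/2}.\tag{5.5}$$

*Step 4: proof of (5.2).* Put $m(s)=M(s)/\sqrt s$. First insert the bound $H(4s)\le C\log N$ into (5.5), and iterate starting from $M(2N^\gamma)\le CN^\gamma$. This gives
$$m(s)\le C\sqrt{\log N}\qquad(N^{2\gamma}\le s\le N^3).\tag{5.6}$$

Next, (4.1) and (5.1) give $H(4s)-H(s)\le C+d\log(1+m(4s))$. So (5.5) implies
$$m(2s)\le2^{-1/2}m(s)+\tfrac1{10}m(4s)+C.$$
In particular,
$$m(s)\le0.9\max\{m(s/2),m(2s)\}+C\qquad(2N^\gamma\le s\le N^3).$$
For $s\in[N^{1+\gamma},N^{5/2}]$, we can iterate this $\lfloor c\log N\rfloor$ times without leaving the range of (5.6). Hence $m(s)\le C$ on that interval. Since $M$ is nondecreasing, (5.2) follows. ∎

Call $\eta^N$ *fully balanced* if all its blocks are $\kappa$-balanced.

**Proposition 5.2.** *Suppose that $\eta^N$ is fully balanced and $x_N/N\to y_0$. Then, outside an event of negligible probability,*
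$$(\eta_t,X_t)\in\mathcal B_N(\kappa/4)\quad\text{for all }t\in[N^\beta,N^3].\tag{5.7}$$
*The processes $(X_{tN^2}/N)_{t\ge0}$ are tight. Every limit point $Z$ is continuous and satisfies $E|Z_t-y_0|\le C\sqrt t$.*

*Proof.* Now (5.3) holds for all $x$ and all $t\ge N^\beta$. Call a configuration bad if some block meeting $B(x_N,2N^4)$ is not $\kappa/4$-balanced. By Chernoff's bound, the probability that $\eta_t$ is bad is negligible, uniformly in $t\ge N^\beta$.

Badness depends on $O(N^{4d})$ sites. So a bad configuration stays bad for time $N^{-5d}$ with probability at least $1/2$. The probability of being bad at some time in $[N^\beta,N^3]$ is therefore at most
$$2N^{5d}\int_{N^\beta}^{N^3+1}P(\eta_t\text{ is bad})\,dt,$$
which is negligible. Together with (2.2), this proves (5.7).

Let $Y_t=X_{N^\beta+tN^2}/N$. The tag moves $o(N)$ during $[0,N^\beta]$, in probability, so it suffices to prove tightness of $Y$. For stopping times $\tau\le T$ and for $h\le\delta$, (5.7), (5.2) and the strong Markov property give
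$$P(|Y_{\tau+h}-Y_\tau|>\varepsilon)\le C\sqrt\delta/\varepsilon+o(1).$$
Aldous' criterion gives tightness. Limit points are continuous because jumps have size $O(1/N)$. The moment bound follows from (5.2) and Fatou's lemma. ∎

**Reduction to fully balanced configurations.** Suppose (H1) and (H2) hold. On every block that does not meet $B(x_N,N\log N)$, replace $\eta^N$ by a balanced pattern. The result is fully balanced and still satisfies (H1).

Run both systems with the same clocks. Their discrepancies move along stirring paths. By a Chernoff bound for random walks and a union bound, with probability tending to one no discrepancy enters $B(x_N,\frac12N\log N)$ before time $TN^2$. By tightness, with probability tending to one the modified tag stays in $B(x_N,\frac14N\log N)$ until then. On these events the two tags coincide up to time $TN^2$.

**We may therefore assume from now on that $\eta^N$ is fully balanced.**

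## 5′. Roadmap for the identification

It remains to identify the limit points. By (4.3), this amounts to computing the limit of the rescaled differences $u_t(y)-u_t(x)$ between neighbouring particles. Section 6 shows that a suitable harmonic function of two particles has a flux determined by its slope. Section 7 shows that the limit is such a function.

## 6. Harmonic cocycles

Fix $a\in(0,1)$. In this section $\eta_0\sim\nu_a$. The language of cocycles and sublinear correctors comes from the random conductance model; see [B].

A *cocycle* is a family $\zeta(\cdot,z)\in L^{3/2}(\nu_a)$, $z\in\mathbb Z^d$, such that almost surely
$$\zeta(\omega,z+z')=\zeta(\omega,z)+\zeta(\tau_z\omega,z').$$
Its *slope* is the vector $v$ such that $\int\zeta(\cdot,z)\,d\nu_a=v\cdot z$. Its *flux* is
$$\mathcal J(\zeta)=\frac12\sum_zp(z)\,z\int\omega(0)\omega(z)\zeta(\omega,z)\,\nu_a(d\omega).$$

Let $\Sigma=\{(\omega,z):z\ne0,\ \omega(0)=\omega(z)=1\}$. Let $\mu$ be the restriction to $\Sigma$ of the product of $\nu_a$ and counting measure. Starting from $\eta_0=\omega$, the transition
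$$(\omega,z)\longmapsto(\tau_{X_1^0}\eta_1,\ X_1^z-X_1^0)$$
defines a Markov kernel $\mathsf P$ on $\Sigma$. By time reversal and translation invariance, $\mathsf P$ is reversible for $\mu$.

A *test function* is a function $h$ on $\Sigma$ that is local in $\omega$ and supported on one value of $z$. By (2.2), $\mathsf Ph$ is continuous in $\omega$ and satisfies $|\mathsf Ph|\le C_he^{-|z|}$.

Call a cocycle *harmonic* if
$$\int\zeta\,(h-\mathsf Ph)\,d\mu=0\quad\text{for all test functions }h.\tag{6.1}$$
Since $\|\zeta(\cdot,z)\|_{3/2}\le C|z|\max_k\|\zeta(\cdot,e_k)\|_{3/2}$, this integral converges and depends continuously on the functions $\zeta(\cdot,e_k)\in L^{3/2}$. By reversibility, (6.1) is equivalent to $\mathsf P\zeta=\zeta$, $\mu$-almost everywhere.

**Proposition 6.1.** *A harmonic cocycle of slope $v$ has flux $a(D-S(a))v$.*

By linearity, this follows from the next two lemmas.

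**Lemma 6.2 (Liouville property).** *A harmonic cocycle of slope zero has flux zero.*

*Proof.* The mean ergodic theorem, applied along each coordinate direction, gives $\|\zeta(\cdot,z)\|_{3/2}=o(|z|)$.

*Step 1: a Caccioppoli inequality.* Let $\boldsymbol\mu(ds_0,ds_1)=\mu(ds_0)\mathsf P(s_0,ds_1)$. This measure is symmetric. Write $s_k=(\omega_k,z_k)$ and $\zeta_k=\zeta(s_k)$. For $n\ge1$ let $\theta(z)=e^{-|z|/n}$ and $\theta_k=\theta(z_k)$. Put
$$\Delta=\zeta_1-\zeta_0,\qquad A=|\zeta_0|+|\zeta_1|,\qquad\Theta=\theta_0+\theta_1,\qquad J=|z_1-z_0|.$$
We have $|\theta_1-\theta_0|\le\Theta J/n$ and $\Theta\le2\theta_0e^J$. Given $s_0$, the variable $J$ has uniformly bounded exponential moments. By symmetry, as $n\to\infty$,
$$\int\Theta(1+J^2)A^{3/2}\,d\boldsymbol\mu\le C\int\theta|\zeta|^{3/2}\,d\mu=o(n^{d+3/2}).\tag{6.2}$$

Let $\chi_k=\mathrm{sgn}(\zeta_k)|\zeta_k|^{1/2}$. Harmonicity and symmetry give
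$$0=2\int\Delta(\theta_1\chi_1-\theta_0\chi_0)\,d\boldsymbol\mu=\int\big[\Theta\Delta(\chi_1-\chi_0)+\Delta(\theta_1-\theta_0)(\chi_0+\chi_1)\big]\,d\boldsymbol\mu.$$
All these integrals converge by (6.2). Moreover $\Delta(\chi_1-\chi_0)\ge\frac12\Delta^2A^{-1/2}$, where the right side is read as $0$ if $A=0$, and $|\chi_0+\chi_1|\le2A^{1/2}$. By Cauchy–Schwarz,
$$\int\Theta\Delta^2A^{-1/2}\,d\boldsymbol\mu\le Cn^{-2}\int\Theta J^2A^{3/2}\,d\boldsymbol\mu=o(n^{d-1/2}).$$
Hölder's inequality now yields
$$\int\Theta|\Delta|^{3/2}\,d\boldsymbol\mu\le\Big(\int\Theta\Delta^2A^{-1/2}\,d\boldsymbol\mu\Big)^{3/4}\Big(\int\Theta A^{3/2}\,d\boldsymbol\mu\Big)^{1/4}=o(n^d).\tag{6.3}$$

*Step 2: $\zeta$ is conserved.* Write $\zeta(\eta;x,y)=\zeta(\tau_x\eta,y-x)$. For $x,y\in\eta_0$ put
$$\Delta(x,y)=\zeta(\eta_1;X_1^x,X_1^y)-\zeta(\eta_0;x,y).$$
The cocycle identity gives $\Delta(0,z)=\Delta(0,y)-\Delta(z,y)$. For fixed $z$, translation invariance and (6.3) therefore imply
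$$E\Big[\eta_0(0)\eta_0(z)|\Delta(0,z)|^{3/2}\;n^{-d}\sum_y\theta(y)\eta_0(y)\Big]\longrightarrow0.$$
The factor $n^{-d}\sum_y\theta(y)\eta_0(y)$ tends in probability to a positive constant. By Fatou's lemma, almost surely $\Delta(x,y)=0$ for all $x,y\in\eta_0$.

*Step 3: conclusion.* Let $x,y$ be a free pair in a typical $\eta_0$. Let $w$ be a particle outside the cycle of Lemma 3.1. That lemma and Step 2 give $\zeta(\eta_0;w,x)=\zeta(\eta_0;w,y)$. So $\zeta$ vanishes almost everywhere on free pairs.

Any two neighbouring particles form a free pair at time $1$ with positive probability. To see this, move the nearest hole along a shortest path until it neighbours the pair, while no other edge touching the path or the pair rings. Since $\eta_1\sim\nu_a$, Step 2 shows that $\zeta$ vanishes almost everywhere on all pairs of neighbouring particles. Hence $\mathcal J(\zeta)=0$. ∎

**Lemma 6.3.** *For every $v$ there is a harmonic cocycle of slope $v$ and flux $a(D-S(a))v$.*

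*Proof.* Write $\mathcal D$ for $\mathcal D_a$ and for its bilinear form. Write $E^*$ for expectation when $\eta_0\sim\nu_a^*$. For $V=V_{v,\psi}$, the function $\mathcal LV=\sum_{\{x,y\}}p(y-x)\nabla_{xy}V$ is local. By reversibility,
$$E^*[\psi'\,\mathcal LV]=-\mathcal D(V,V_{0,\psi'})\qquad(\psi'\text{ local}).\tag{6.4}$$

*Step 1: construction.* Let $\delta_TV=V(\eta_T,X_T^0)-V(\eta_0,0)$. The martingale
$$\delta_TV-\int_0^T\mathcal LV(\tau_{X_s^0}\eta_s)\,ds$$
has second moment $2T\mathcal D(V)$. Under time reversal its first term is odd and its second term is even, so the two are orthogonal. Hence
$$E^*(\delta_TV)^2\le2T\mathcal D(V).$$

Define $\zeta_V(\omega,z)=V(\omega,\pi(z))-V(\omega,\pi(0))$. With $k(\omega)=V(\omega,\pi(0))$, this equals $v\cdot z+k(\tau_z\omega)-k(\omega)$. So $\zeta_V$ is a cocycle of slope $v$.

Apply (3.1) with $f=V(\eta_0,\cdot)$ and $\Gamma=V$, and average over $\nu_a$. This gives $E[R(0)^{-K}\zeta_V(\eta_0,e_j)^2]\le C\mathcal D(V)$. Since $R(0)$ has all moments, Hölder's inequality gives
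$$\|\zeta_V(\cdot,e_j)\|_{3/2}^2\le C\mathcal D(V).\tag{6.5}$$

Let $V_n=V_{v,\psi_n}$ be a minimizing sequence in (1.1). It is Cauchy for $\mathcal D$. In the Hilbert space completion, it converges to the projection of $V_{v,0}$ onto the orthogonal complement of the functions $V_{0,\psi}$. Consequently there are $\varepsilon_n\to0$ such that, for all local $\psi$ and all $e\in\mathbb R^d$,
$$|\mathcal D(V_n,V_{0,\psi})|\le\varepsilon_n\mathcal D(V_{0,\psi})^{1/2},\qquad\mathcal D(V_{e,0},V_n)\to e\cdot S(a)v.\tag{6.6}$$
By (6.5) applied to differences, $\zeta_{V_n}$ converges in $L^{3/2}$ to a cocycle $\zeta$ of slope $v$.

*Step 2: harmonicity.* Let $P_s$ be the semigroup in (F2), and put $\xi_n=\int_0^1P_s\mathcal LV_n\,ds$. On $\Sigma$,
$$(\mathsf P\zeta_{V_n}-\zeta_{V_n})(\omega,z)=\xi_n(\tau_z\omega)-\xi_n(\omega).$$
Let $g_n=\int_0^1P_s\xi_n\,ds$. By the spectral theorem, the Dirichlet form of $g_n$ is at most $\|\xi_n\|_2^2$. By (6.4), (6.6) and the core property,
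$$\|\xi_n\|_2^2=E^*[g_n\,\mathcal LV_n]\le\varepsilon_n\|\xi_n\|_2.$$
Thus $\xi_n\to0$ in $L^2(\nu_a^*)$, and $\zeta$ satisfies (6.1).

*Step 3: the flux.* On $\Sigma$ we have $\zeta_{V_n}(\omega,z)=v\cdot z+\psi_n(\tau_z\omega)-\psi_n(\omega)$. Translation invariance and the symmetry of $p$ give
$$e\cdot\mathcal J(\zeta_{V_n})=a^2\,e\cdot Dv-a\sum_zp(z)(e\cdot z)\int\omega(z)\psi_n\,d\nu_a^*=a^2\,e\cdot Dv+aE^*[\psi_n\,\mathcal LV_{e,0}].$$
Now use (6.4) and $\mathcal D(V_{e,0},V_{v,0})=(1-a)\,e\cdot Dv$. The right side becomes
$$a\,e\cdot Dv-a\,\mathcal D(V_{e,0},V_n).$$
By (6.6), this tends to $a\,e\cdot(D-S(a))v$. ∎

## 7. The forward equation

Let $\mathcal A_t=S(\rho):\nabla^2+b\cdot\nabla$ be the generator of (1.2).

**Proposition 7.1.** *Assume (H1) and full balance. Let $Z$ be a limit point of $(X_{tN^2}/N)_{t\ge0}$, and let $q_t$ be the law of $Z_t$. Then*
$$\int_0^\infty\!\!\int(\partial_t+\mathcal A_t)\phi\;dq_t\,dt=0\qquad\text{for all }\phi\in C_c^\infty((0,\infty)\times\mathbb R^d).\tag{7.1}$$

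The proof uses two-scale convergence in the spirit of Nguetseng and Allaire [Al], with the local configuration as the fast variable.

*Proof.* For a random field $F(t,x)$, write
$$\langle F\rangle_N=\int_0^\infty N^{-d}\sum_xEF(t,x)\,dt.$$
Let $\mathcal X=(0,\infty)\times\mathbb R^d\times\Omega$. Inside the brackets, functions on $\mathcal X$ are evaluated at $(t,x/N,\tau_x\eta_{tN^2})$.

*Step 1: local equilibrium of the unlabelled process.* We claim that
$$\langle\varphi\rangle_N\to\int\varphi\,d\lambda\quad(\varphi\in C_c(\mathcal X)),\qquad\lambda=dt\,dy\,\nu_{\rho(t,y)}(d\omega).\tag{7.2}$$
Every vague limit point has the form $dt\,dy\,\lambda_{t,y}(d\omega)$. Apply Dynkin's formula to a local function, integrate against a smooth function of $(t,x/N)$, and divide by $N^2$. This shows that almost every $\lambda_{t,y}$ is invariant. By (F1), it is a mixture of Bernoulli measures.

By (F1), (H1) and the local central limit theorem, the mixing measure has mean $\rho(t,y)$ and second moment at most $\rho(t,y)^2$. It is therefore a point mass, which proves (7.2).

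*Step 2: compactness.* Define
$$U_N(t,x)=N^d\tilde u_{tN^2}(x),\qquad\zeta_N(t,x;z)=N\big(U_N(t,x+z)-U_N(t,x)\big).$$
Since $R(x)\ge1+|\pi(x)-x|_\infty$ and $K>d$, we have $\sum_xR(x)^{-K}\tilde u_t(x)^2\le C\sum_xu_t(x)^2$. Thus (4.2) and (5.1) give, for $0<\delta<T$,
$$\big\langle\mathbf 1_{[\delta,T]}(t)\,R^{-K}\big(U_N^2+\zeta_N(\cdot\,;e_k)^2\big)\big\rangle_N\le C_{\delta,T}.$$

By (F1) and (5.3), all moments of $R(x)$ are bounded uniformly in $x$ at these times. Let $\mathcal K\subset(0,\infty)\times\mathbb R^d$ be compact. Hölder's inequality and telescoping give
$$\langle\mathbf 1_{\mathcal K}U_N^{3/2}\rangle_N\le C_{\mathcal K},\qquad\langle\mathbf 1_{\mathcal K}|\zeta_N(\cdot\,;z)|^{3/2}\rangle_N^{2/3}\le C_{\mathcal K}|z|\quad(|z|\le N).\tag{7.3}$$
Using $\sum_xu_t(x)=1$ when $|z|>N$, we also have, for all $z$,
$$\langle\mathbf 1_{\mathcal K}\,\omega(0)\omega(z)\,|\zeta_N(\cdot\,;z)|\rangle_N\le C_{\mathcal K}|z|.\tag{7.4}$$

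Pass to a subsequence along which the functionals $\varphi\mapsto\langle U_N\varphi\rangle_N$ and $\varphi\mapsto\langle\zeta_N(\cdot\,;z)\varphi\rangle_N$ converge on $C_c(\mathcal X)$, for every $z$. By (7.2) and (7.3), the limits are locally bounded by a multiple of $\|\varphi\|_{L^3(\lambda)}$. They therefore have densities $U$ and $\zeta(\cdot\,;z)$ in $L^{3/2}_{\rm loc}(\lambda)$.

Shifting $x$ by a fixed vector $z$ before the limit corresponds to applying $\tau_z$ to $\omega$ after the limit. This has three consequences.

1. Since $U_N(t,x+z)-U_N(t,x)=\zeta_N/N$, the function $U$ is shift invariant in $\omega$. By ergodicity, $U=U(t,y)$. This is local equilibrium as seen from the tag. Testing against $\phi(t,y)\omega(0)$ gives
$$q_t(dy)\,dt=\rho U\,dy\,dt.\tag{7.5}$$
2. For almost every $(t,y)$, the function $\zeta_{t,y}(\omega,z)=\zeta(t,y,\omega;z)$ is a cocycle for $\nu_{\rho(t,y)}$.
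3. Summation by parts against smooth $\phi(t,y)$ shows that $U$ has a weak spatial gradient, and that $\nabla U(t,y)$ is the slope of $\zeta_{t,y}$.

*Step 3: the limit cocycle is harmonic.* For $F$ satisfying $|F(\eta,x,x')|\le Ce^{-|x-x'|}$, set
$$\Xi_t(F)=E\sum_{\substack{x,x'\in\eta_t\\ x\ne x'}}(u_t(x')-u_t(x))F(\eta_t,x,x')=E\sum_{x\in\eta_t\setminus\{X_t\}}\big[F(\eta_t,x,X_t)-F(\eta_t,X_t,x)\big].$$
Put $\widehat F(\eta,x,x')=E_\eta F(\eta_1,X_1^x,X_1^{x'})$. The second expression for $\Xi_t$ and the Markov property give
$$\Xi_{t+1}(F)=\Xi_t(\widehat F).$$

Take $F_t(\eta,x,x+z)=\phi(t,x/N)h(\tau_x\eta,z)$, where $h$ is a test function on $\Sigma$ and $\phi$ is as in (7.1). For large $N$, a shift of the time variable gives
$$N\int\Xi_{tN^2}(F_t)\,dt=N\int\Xi_{tN^2}\big(\widehat F_{t+N^{-2}}\big)\,dt.\tag{7.6}$$
By (2.2),
$$\widehat F_{t+N^{-2}}(\eta,x,x+z)=\phi(t,x/N)\,\mathsf Ph(\tau_x\eta,z)+O(N^{-1}e^{-|z|}).$$
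The error vanishes for $t$ outside a fixed compact subinterval of $(0,\infty)$. It is $O(e^{-N}e^{-|z|})$ when $x/N$ is at distance more than $1$ from the spatial support of $\phi$.

The contribution of the error to (7.6) is therefore $O(1/N)$: use (7.4) near the support of $\phi$, and $\sum_xu_t(x)=1$ away from it. Thus (7.6) says that
$$\sum_{z\ne0}\big\langle\phi\,\omega(0)\omega(z)\,\zeta_N(\cdot\,;z)\,(h-\mathsf Ph)(\omega,z)\big\rangle_N\longrightarrow0.$$
Each term converges by Step 2, and (7.4) gives a summable bound in $z$. The function $\phi$ is arbitrary, and countably many test functions $h$ span all the others. So $\zeta_{t,y}$ satisfies (6.1) for almost every $(t,y)$.

*Step 4: passage to the limit.* By Proposition 6.1,
$$\mathcal J(\zeta_{t,y})=\rho\,(D-S(\rho))\nabla U.$$
Apply (4.3) at time $tN^2$ to $\phi(t,\cdot/N)$, and integrate in $t$. The second term of (4.3) contributes
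$$\frac12\sum_zp(z)\big\langle\omega(0)\omega(z)\,\zeta_N(\cdot\,;z)\;z\cdot\nabla\phi\big\rangle_N+o(1).$$
This converges to $\iint\nabla\phi\cdot\mathcal J(\zeta_{t,y})\,dy\,dt$. Using (7.5), we obtain
$$\iint\Big[\rho U\,(\partial_t\phi+D:\nabla^2\phi)+\rho\,\nabla\phi\cdot(D-S(\rho))\nabla U\Big]\,dy\,dt=0.$$
Integrate the last term by parts, using (F3). Since
$$D:\nabla^2\phi-\rho^{-1}\nabla\cdot\big(\rho\,(D-S(\rho))\nabla\phi\big)=\mathcal A_t\phi,$$
this is (7.1). ∎

## 8. Proof of Theorem 1.1

We have $\kappa\le\rho\le1-\kappa$ and $|\nabla^k\rho(t,\cdot)|\le C_kt^{-k/2}$. By (F2) and (F3), $\mathcal A_t$ is uniformly elliptic and $|b|\le Ct^{-1/2}$. On $[s,\infty)$, for any $s>0$, the coefficients and all their derivatives are bounded.

So (1.2) is well posed when started at a time $s>0$. It has Feller transition kernels $\mathsf Q_{s,t}$. The next lemma deals with the possible singularity at time zero.

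**Lemma 8.1.** *There is at most one family of probability measures $(q_t)_{t>0}$ such that*
$$q_s\mathsf Q_{s,t}=q_t\quad(0<s<t),\qquad\sup_{0<t\le1}t^{-1/2}\int|y-y_0|\,q_t(dy)<\infty.\tag{8.1}$$

*Proof.* Take $y_0=0$. Let $\mathsf K_s(y,\cdot)$ be the law of $Z_{4s}/(2\sqrt s)$ given $Z_s=\sqrt s\,y$. The bounds on the coefficients give
$$\int|y'|\,\mathsf K_s(y,dy')\le|y|/2+C.$$

After parabolic rescaling to the time interval $[1,4]$, the operators are uniformly elliptic, with coefficients bounded and Lipschitz uniformly in $s$. The transition density of such an operator has a Gaussian lower bound that depends only on these constants [Ar]. Hence, for every $A$, the measures $\mathsf K_s(y,\cdot)$ with $|y|\le A$ dominate $c_A$ times the uniform law on the unit ball, uniformly in $s$.

Under these drift and minorization conditions, Harris' theorem in the form of [HM, Theorem 1.3] gives a one-step contraction. There are $\varepsilon>0$ and $\vartheta<1$, depending only on the constants above, such that every $\mathsf K_s$ contracts the distance
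$$\int(1+\varepsilon|y|)\,|q-q'|(dy)$$
between probability measures by the factor $\vartheta$.

Consider two families satisfying (8.1), each rescaled at time $s$ by $s^{-1/2}$. Their distance at time $4^{-j}t$ is bounded uniformly in $j$. Their distance at time $t$ is therefore at most $C\vartheta^j$ for every $j$, so it is zero. ∎

**One-time distributions.** Let $Z$ be a limit point, with marginals $q_t$. These are weakly continuous in $t$ and satisfy (7.1).

For $f\in C_c^\infty(\mathbb R^d)$, the function $(r,y)\mapsto\mathsf Q_{r,t}f(y)$ solves the backward equation on $[s,t]$ and has bounded derivatives there. Inserting it into (7.1), with cutoffs in space and time, gives $q_s\mathsf Q_{s,t}=q_t$. Proposition 5.2 supplies the moment bound in (8.1). Together with the reduction in Section 5, this proves:

> **(∗)** For every sequence satisfying (H1) and (H2), and every $t>0$, the law of $X_{tN^2}/N$ converges to $q_t$, where $(q_t)$ is the unique family satisfying (8.1).

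**Finite-dimensional distributions.** Fix $0<s<t$ and a bounded continuous function $f$. By (5.7), the state at time $sN^2$ lies in $\mathcal B_N(\kappa/4)$ with probability tending to one.

By (F1), occupation variables at distinct sites have nonpositive covariance. So the empirical measure at time $sN^2$ converges in probability to $\rho(s,y)\,dy$. Choose $\varepsilon_N\to0$ so that, with probability tending to one, it is within $\varepsilon_N$ of this limit in a fixed metric for vague convergence.

For each $A$, we claim that
$$E_\eta f\big(X^x_{(t-s)N^2}/N\big)-\mathsf Q_{s,t}f(x/N)\longrightarrow0\tag{8.2}$$
uniformly over states $(\eta,x)$ that have these two properties and satisfy $|x|\le AN$.

Suppose not. Then (8.2) fails along a subsequence of such states with $x/N\to y$. This subsequence satisfies (H1) and (H2), with initial profile $\rho(s,\cdot)$. For that profile, the family in (8.1) is $(\mathsf Q_{s,s+r}(y,\cdot))_{r>0}$. This contradicts (∗) and the continuity of $\mathsf Q_{s,t}f$.

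By (8.2), tightness and the Markov property of the particle system, every limit point $Z$ is Markov on $(0,\infty)$ with kernels $\mathsf Q_{s,t}$. Its marginals are fixed by (∗), so the limit point is unique in law.

The limit solves the martingale problem for $\mathcal A_t$ on every interval $[s,\infty)$ with $s>0$. It is continuous at $0$, and the bound $Ct^{-1/2}$ on $b$ is integrable near $0$. Letting $s\downarrow0$ shows that it is a weak solution of (1.2).

Finally, any weak solution of (1.2) is Markov with kernels $\mathsf Q_{s,t}$ at positive times, and its marginals satisfy (8.1). Lemma 8.1 therefore gives uniqueness in law. This completes the proof of Theorem 1.1. ∎
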